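\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Main}{Theorem}
\renewcommand{\theMain}{\Alph{Main}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Aff}{\mathbb A}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\ba}{\mathbf a}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\hhat}{\hat h}
\DeclareMathOperator{\var}{var}

\begin{document}

\title[Periodic points and small heights for H\'enon maps]{Periodic points and small heights for families of H\'enon maps over a base of any dimension}
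\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove relative Manin--Mumford and relative Bogomolov theorems for plane polynomial automorphisms. Given any number of families of H\'enon type with marked points, over a complex variety of any dimension, we give a necessary and sufficient condition for the simultaneously periodic parameter values to be Zariski dense. Over $\Qbar$ we do the same for parameters of small canonical height. We also determine when the wedge product of the associated Green currents is nonzero. There is no assumption on the degrees, on the Jacobians, or on non-degeneracy.
\end{abstract}

\maketitle

\section*{Introduction}

This paper concerns the parameters at which several marked points in families of H\'enon maps become periodic at once. An automorphism of $\Aff^2$ over an algebraically closed field of characteristic zero is of \emph{H\'enon type} if it is conjugate to
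\[
 h_{m-1}\circ\dots\circ h_0,\qquad h_k(x,y)=(p_k(x)+\delta_ky,\ x),
\]
where $m\ge1$, $\delta_k\ne0$, and $p_k$ is monic of degree $d_k\geq2$ with no term of degree $d_k-1$. Such a composition is called a \emph{normal form}. By Friedland--Milnor \cite{FM}, these are all the automorphisms of dynamical degree $>1$, and each has finitely many normal forms.

Let $X$ be an irreducible complex variety. Let $f_1,\dots,f_g$ be algebraic families of automorphisms of H\'enon type over $X$, and let $P_1,\dots,P_g\colon X\to\Aff^2$ be morphisms. We ask when
\[
 \Sigma:=\{t\in X(\CC)\mid P_i(t)\text{ is periodic for }f_{i,t}\text{ for all }i\}
\]
is Zariski dense. Periodicity of one point imposes two conditions on $t$, so density should require $\dim X\geq2g$. Hsia--Kawaguchi \cite{HK}, following Dujardin--Favre \cite{DF}, showed that a reversing symmetry defeats this count. They asked, for one-parameter families, whether symmetries explain all exceptions. We show that they do in every dimension. The correct count treats the forward and the backward orbit of a point as two objects, each imposing one condition.

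A \emph{marked map} is a pair $\ba=(f,P)$ with $f$ of H\'enon type and $P\in\Aff^2$. A marked map \emph{over $X$} is one defined over an algebraic closure of the function field of $X$. We use the following terms.
\begin{itemize}
\item $(f,P)$ and $(f',P')$ are \emph{related} if $\sigma f^a\sigma^{-1}=f'^{\,b}$ and $\sigma(P)=P'$ for some polynomial automorphism $\sigma$ and \emph{positive} integers $a,b$. This is an equivalence relation. Marked maps are \emph{independent} if they are pairwise unrelated and none of their points is periodic.
\item The \emph{coordinates} of a marked map in normal form are the $\delta_k$, the free coefficients of the $p_k$, and the two coordinates of $P$. For a finite set $J$ of marked maps over $X$, let $\var(J)$ be the transcendence degree, over the constants, of the coordinates of their normal forms. It depends only on their classes (Lemma~\ref{lem:sym}). A set is \emph{admissible} if $\var(J)\ge\#J$ for every finite subset $J$.
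\item A \emph{reversing involution} of $f$ is an involution $\sigma$ with $\sigma f^a\sigma=f^{-a}$ for some $a\geq1$. Its fixed locus is either a curve, called a \emph{mirror} of $f$, or a single point, called a \emph{centre} of $f$.
\end{itemize}

For each $i$ such that $P_i$ is not periodic over $X$, let $\cA_i$ consist of the classes of $(f_i,P_i)$ and $(f_i^{-1},P_i)$. If $P_i$ is a centre of $f_i$, we also include the classes of $(f_i,P')$ for all centres $P'$ of $f_i$. Put $\cA=\bigcup\cA_i$.

\begin{Main}[see Section~\ref{sec:per}]\label{A}
The set $\Sigma$ is Zariski dense in $X$ if and only if $\cA$ is admissible. In particular, $\Sigma$ is not Zariski dense when $\#\cA>\dim X$.
\end{Main}

For example, suppose that the $2g$ marked maps $(f_i^{\pm1},P_i)$ are independent and that each has $\var=\dim X$. Then $\Sigma$ is dense exactly when $\dim X\ge2g$. Since $X$ may be any subvariety of a fibered product of families of planes, Theorem~\ref{A} describes all such subvarieties with dense periodic points.

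Theorem~\ref{A} is the counterpart of the relative Manin--Mumford theorem of Gao--Habegger \cite{GH} for abelian schemes. DeMarco--Mavraki \cite{DM} conjectured a version for polarized endomorphisms, and a proof for split maps of $(\mathbb P^1)^k$ has recently appeared \cite{DAO}. H\'enon maps are not polarized, and for them the known results concern bases of dimension at most one. Gauthier--Zhang \cite{GZ} proved the conjecture of \cite{DF} for a single map, which is the case of Theorem~\ref{A} where $g=1$, $f_1$ is constant and $X$ is a plane curve. One-parameter families were treated by Y.~Zhang \cite{Zh} and Abboud--Zhang \cite{AZ} under conditions on the Jacobians.

For $\dim X=1$, Theorem~\ref{A} says that a non-periodic marked point with infinitely many periodic parameter values is fixed by a reversing involution, and that two such points with infinitely many common values are related. These are the relations sought in \cite{HK}, with the symmetries allowed to be polynomial and defined over a finite cover of the base.

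\subsection*{Parameters of small height}
For a marked map $\ba=(f,P)$ over $\Qbar$, in normal form of degree $d$, let $\hhat(\ba)=\lim d^{-n}h(f^n(P))$ be the \emph{forward} canonical height of Kawaguchi \cite{Ka}.

\begin{Main}[see Section~\ref{sec:small}]\label{B}
Let $\ba_1,\dots,\ba_g$ be independent marked maps in normal form, with coordinates regular on an irreducible variety $X$ over $\Qbar$. The following are equivalent.
\begin{enumerate}
\item[(i)] For every $\varepsilon>0$, the set $\{t\in X(\Qbar)\mid\sum_i\hhat(\ba_i(t))<\varepsilon\}$ is Zariski dense.
\item[(ii)] $\{\ba_1,\dots,\ba_g\}$ is admissible.
\end{enumerate}
\end{Main}

Thus, if $g>\dim X$, the sum of the heights has a positive lower bound on a dense Zariski open set.

\subsection*{Non-degeneracy}
To apply equidistribution over a base of higher dimension, one must know that a product of Green currents does not vanish. Let $G_i(t)$ be the forward escape rate of $\ba_i(t)$, and put $T_i=dd^cG_i$. The next theorem plays the role of Gao's theorem on the rank of the Betti map \cite{Gao}; compare \cite{DM2} for maps of $\mathbb P^1$.

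\begin{Main}[see \S\ref{ss:C}]\label{C}
Let $\ba_1,\dots,\ba_g$ be marked maps in normal form, with coordinates regular on a smooth irreducible complex variety. Then $T_1\wedge\dots\wedge T_g\neq0$ if and only if they are independent and form an admissible set.
\end{Main}

\subsection*{Methods}
Where all the marked points escape, we use Mahler's method to show that the derivatives of the $G_i$ satisfy no multilinear relation. The auxiliary polynomial is built as in Xie's algebraicity criterion \cite{Xie}, which Gauthier--Zhang applied to B\"ottcher functions of H\'enon maps, and as in Adamczewski--Faverjon \cite{AF}.

The main difficulty is that there need not, a priori, be a parameter where all the points escape. We exclude this situation twice. For Theorem~\ref{C} we show that a Green function vanishes to more than first order at valuations where the map is not integral. For Theorem~\ref{B} we show that otherwise the equilibrium measure would be multiplicative on polynomials, and we compute that it is not.

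Section~\ref{sec:prelim} fixes notation and recalls known results. Section~\ref{sec:mahler} contains the transcendence argument. Theorems~\ref{C}, \ref{B} and~\ref{A} are proved, in this order, in Sections~\ref{sec:nondeg}, \ref{sec:small} and~\ref{sec:per}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Green functions}\label{ss:green}
Let $\ba=(f,P)$ be in normal form. Extend $p_k,\delta_k,d_k$ to $k\in\ZZ$ with period $m$, and put
\[
 D_0=1,\quad D_{k+1}=d_kD_k,\quad d=D_m,\quad
 \kappa_k=\min\{1,\ d_k-1-1/d_{k-1}\}\in[\tfrac12,1].
\]
Writing $P=(x_0,x_{-1})$, we have $f^n(P)=(x_{nm},x_{nm-1})$, where
\begin{equation}\label{rec}
 x_{k+1}=p_k(x_k)+\delta_kx_{k-1}.
\end{equation}
Suppose that the ground field, here of any characteristic, has an absolute value. Let $\lambda\geq0$ bound $\log|c|$ for every coordinate $c$ and for $c=\delta_k^{-1}$, with $\lambda\geq1$ in the archimedean case. There is a constant $C$, depending only on the degrees, such that once $|x_k|$ exceeds $e^{C\lambda}$ the leading term dominates \eqref{rec} at all later steps (see \cite{BS,Ka}). Hence $G=\lim D_k^{-1}\log^+|x_k|$ exists and, after enlarging $C$,
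\begin{equation}\label{est}
 \bigl|\log^+|x_k|-D_kG\bigr|\le C\lambda\qquad(k\geq0).
\end{equation}
In the nonarchimedean case, if $D_kG>C\lambda$, then $|x_{k-1}|=|x_k|^{1/d_{k-1}}$ and
\begin{equation}\label{esc}
 \log|x_k|=D_kG,\qquad |x_{k+1}/x_k^{d_k}-1|\le e^\lambda|x_k|^{-1-\kappa_k}<1 .
\end{equation}

Over $\CC$, the function $G$ is continuous and plurisubharmonic in all the coordinates of $\ba$, and it is pluriharmonic where positive. There $\omega:=2\partial G$ is a holomorphic $1$-form. Let $\Omega(\ba)$ be the vector whose entries are the constant $1$ and the coefficients of $\omega$ in the basis $\{dc\}$, where $c$ runs over all the coordinates. Differentiating $G(f,f(P))=d\cdot G(f,P)$ gives
\begin{equation}\label{fe}
 \Omega(f,P)=M(f,P)\,\Omega(f,f(P)),
\end{equation}
where $M$ is an everywhere invertible matrix of polynomials over $\QQ$.

For $P=(x,y)$ with $|x|$ large and $|y|<|x|$, we have $G=\log|\varphi|$, where
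$\varphi=x\prod_{k\ge0}(x_{k+1}/x_k^{d_k})^{1/D_{k+1}}$
is the B\"ottcher function \cite{HO}. The product shows that the entries of $\Omega$ are convergent power series in
\[
 u=1/x,\qquad w=y/x,
\]
whose coefficients are polynomials over $\QQ$ in the coefficients of $f$. It also shows that for each $k\geq1$, locally uniformly in $f$,
\begin{equation}\label{bott}
 x_k-\varphi^{D_k}=O(|x|^{-D_k/2}).
\end{equation}

For fixed complex $f$, let $G^\pm_f$ be the forward and backward Green functions on $\CC^2$, and $\mu_f=dd^cG_f^+\wedge dd^cG_f^-$. We use three known facts.
\begin{enumerate}
\item[(F1)] $f$ has no periodic algebraic curve \cite{BS} and no invariant algebraic foliation \cite{Br}. Taking an eigenvector, we see that $f$ preserves no nonzero finite-dimensional space of polynomial $1$-forms or vector fields.
\item[(F2)] A positive closed $(1,1)$-current on $\CC^2$ of finite Fubini--Study mass, supported on $\{G_f^-=0\}$, is a multiple of $dd^cG_f^-$ (Forn\ae ss--Sibony; see \cite{DS}).
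\item[(F3)] The $d^n$ fixed points of $f^n$, counted with multiplicity, equidistribute to $\mu_f$ \cite{BLS}.
\end{enumerate}

\subsection{Symmetries}
Let $E$ be the group of automorphisms $\sigma$ with $\sigma f^a\sigma^{-1}=f^{\pm a}$ for some $a\ge1$, and let $E^+$ be the subgroup where the sign is $+$. By Lamy \cite[\S4]{La}, $\langle f\rangle$ has finite index in $E$. So there is a surjection $\ell\colon E^+\to\ZZ$ with finite kernel $H$, and conjugation by an element of $E\setminus E^+$ changes the sign of $\ell$. Every involution of $\Aff^2$ is conjugate to $(x,-y)$ or $(-x,-y)$; see \cite{GM}.

\begin{Lemma}\label{lem:sym}
\begin{enumerate}
\item If two marked maps in normal form are related, the coordinates of each are algebraic over the field generated by the coordinates of the other.
\item A non-periodic point $P$ has trivial stabilizer in $E^+$. Moreover, $(f,P)$ and $(f^{-1},P)$ are related if and only if a reversing involution fixes $P$.
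\item If a centre is periodic, every reversing involution has a fixed point in its $E$-orbit. In particular all centres are then periodic.
\item If $P$ is a non-periodic centre and $f$ has no mirror, there is a centre $P'$ such that $(f,P')$ is not related to $(f,P)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) Work over $\CC$. Each $f^a$ has finitely many normal forms and a countable centralizer. So only countably many marked maps in normal form are related to $\ba$. This set is stable under the automorphisms of $\CC$ fixing the coordinates of $\ba$.

(2) An element of $E^+$ fixing $P$ fixes the orbit of $P$ under an iterate, which is Zariski dense by (F1). Apply this to $\sigma^2$ for the second assertion.

(3) The $E$-orbit is finite, and some involution has exactly one fixed point on it. So its cardinality is odd, and every involution has a fixed point on it.

(4) Let $\sigma$ be the reversing involution fixing $P$. If $\#H$ were even, $H$ would contain an odd number of involutions. One of them would commute with $\sigma$ and so fix $P$, contrary to (2). Thus $\#H$ is odd. Take $\tau$ with $\ell(\tau)=1$. As $(\sigma\tau)^2\in H$, the element $\sigma'=(\sigma\tau)^{\#H}$ is a reversing involution with $\ell(\sigma\sigma')=1$. Let $P'$ be its centre. If $P'=\tau'(P)$ with $\tau'\in E^+$, then $\sigma'=\tau'\sigma\tau'^{-1}$ by (2). This gives $\ell(\sigma\sigma')=-2\ell(\tau')$, a contradiction.
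\end{proof}

\subsection{Families: setting}\label{ss:setting}
Our theorems are unaffected by a dominant generically finite base change. So we always take $X$ smooth and affine, and the $\ba_i$ in normal form, with all coordinates and all $\delta_k^{-1}$ in $\cO(X)$. We write $x_{i,k},D_{i,k},G_i,\omega_i,\Omega_i,\hhat_i$ for the objects attached to $\ba_i$, viewed as functions or forms on $X$.

Over a number field, embed $X$ as a closed subvariety of an affine space and put $\lambda_v(t)=\log^+\|t\|_v+c_v$, with suitable $c_v\ge0$, almost all zero. Then \eqref{est} holds with $\lambda=\lambda_v$ and a constant independent of the place $v$. Hence
\begin{equation}\label{hest}
 |h(x_{i,k}(t))-D_{i,k}\hhat_i(t)|\le C(h(t)+1).
\end{equation}
By Northcott's theorem, $\hhat_i(t)=0$ if and only if $\ba_i(t)$ is periodic. A sequence in $X(\Qbar)$ is \emph{generic} if every proper subvariety contains only finitely many of its terms.

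\begin{Theorem}[{Yuan--Zhang \cite[\S\S5.3--5.4]{YZ}}]\label{thm:YZ}
Let $X$ have dimension $r$ over a number field contained in $\CC$. Let $\overline L$ be a nef adelic $\QQ$-line bundle on $X$ with geometric degree $L^r>0$. If $(t_j)$ is generic and $h_{\overline L}(t_j)\to0$, then the Galois orbits of the $t_j$ equidistribute on $X(\CC)$ to the probability measure $c_1(\overline L)^r/L^r$.
\end{Theorem}

\section{Linear independence of derivatives of Green functions}\label{sec:mahler}

\subsection{Invariant subvarieties}
Let $F=f_1\times\dots\times f_g$ act on $\Aff^{2g}$, with coordinates $z=(z_1,\dots,z_g)$, over an algebraically closed field $K$ of characteristic zero. For two factors, the next lemma is essentially in \cite[\S2]{GZ}.

\begin{Lemma}\label{lem:inv}
\begin{enumerate}
\item $F$ has no invariant hypersurface.
\item If $F^*$ extends to an endomorphism of a finite extension $L$ of $K(z)$, then $L=K(z)$.
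\item An irreducible $Z\subsetneq\Aff^{2g}$ with $F(Z)=Z$ lies in $\{z_i=\mathrm{const}\}$ for some $i$, or in $\{z_j=\sigma(z_i)\}$ for some $i\ne j$ and some automorphism $\sigma$ with $\sigma f_i\sigma^{-1}=f_j$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) Its equation $Q$ would satisfy $Q\circ F=cQ$. If $Q$ involves $z_1$, the differentials of the polynomials $Q(\cdot,z_2,\dots,z_g)$ span a space forbidden by (F1).

(2) The endomorphism is an automorphism, by comparison of degrees. The branch locus of the normalization of $\Aff^{2g}$ in $L$ is invariant and of pure codimension one, hence empty. Finally, $\Aff^{2g}$ is simply connected.

(3) After projecting, we may assume that $Z$ dominates every product of $g-1$ factors. If $g=1$, then $Z$ is a point by (1). Otherwise, (1) and (2) show that $Z$ is the graph of a rational map $z_g=\sigma_q(z_1)$, where $q=(z_2,\dots,z_{g-1})$. Its polar locus is invariant, so the map is polynomial. Exchanging $z_1$ and $z_g$ shows that every $\sigma_q$ is an automorphism.

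We have $\sigma_{F'(q)}=f_g\sigma_qf_1^{-1}$, where $F'$ is the product of the middle factors. So the vector fields $(\partial_\xi\sigma_q)\circ\sigma_q^{-1}$, for all $q$ and all tangent vectors $\xi$ at $q$, are permuted by $f_g$. They have bounded degree, hence vanish by (F1). Thus $\sigma_q$ does not depend on $q$.
\end{proof}

\begin{Lemma}\label{lem:dense}
Let $(f_i,P_i)$, $1\le i\le g$, be independent and in normal form. Put $n_i(l)=\lfloor l/\log\deg f_i\rfloor$. Then the points $z^{(l)}=(f_i^{n_i(l)}(P_i))_i$, $l\geq1$, are Zariski dense in $\Aff^{2g}$.
\end{Lemma}

\begin{proof}
Let $Z$ be minimal among the closed subsets for which $\{l\mid z^{(l)}\in Z\}$ has positive upper density. It is irreducible. By the pigeonhole principle, there are arbitrarily large $b$ such that $\{l\mid z^{(l)},z^{(l+b)}\in Z\}$ has positive upper density. For one such $b$, the vector $(n_i(l+b)-n_i(l))_i$ has positive entries and takes finitely many values. So there is $F'=\prod f_i^{m_i}$, with all $m_i\geq1$, such that $Z\cap F'^{-1}(Z)$ is visited with positive upper density. Minimality gives $F'(Z)=Z$. By Lemma~\ref{lem:inv}(3) and independence, $Z=\Aff^{2g}$.
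\end{proof}

\subsection{Independence as power series}

\begin{Lemma}\label{lem:func}
Let $f$ be in normal form over a field $K$ of characteristic zero. The entries of $\Omega(f,\cdot)$, viewed in $K[[u,w]]$, are linearly independent over $K(x,y)$.
\end{Lemma}

\begin{proof}
We may take $K=\CC$. A relation reads $\omega(\xi)=b$, where $\xi=\sum_c\xi_c\,\partial/\partial c$ and $b,\xi_c\in\CC[x,y]$. By \eqref{bott} and Cauchy's estimates, on $|y|<|x|/2$ we have
\[
 \xi(x_k)-D_kbx_k=(\xi-D_kb)(x_k-\varphi^{D_k})=O(|x|^{C-D_k/2}),
\]
with $C$ independent of $k$. The left side is a polynomial, so it vanishes for all large $k$. Applying $\xi$ to \eqref{rec} now gives
\[
 \bigl((D_{k+1}-D_{k-1})b\delta_k-\xi(\delta_k)\bigr)x_{k-1}
 =(\xi p_k)(x_k)+D_kb\,\bigl(x_kp_k'(x_k)-d_kp_k(x_k)\bigr),
\]
where $\xi p_k$ is obtained by applying $\xi$ to the coefficients of $p_k$. This is a linear relation among $1,x_{k-1},x_k,x_k^2,\dots$ with coefficients of bounded degree. The degrees of these polynomials differ by at least $D_{k-1}$, so all the coefficients vanish for large $k$. Since $\delta_k$ and $\xi(\delta_k)$ are periodic in $k$, we get $b=0$, and then $\xi(\delta_k)=0$ and $\xi p_k=0$. Finally, $\xi(x_k)=\xi(x_{k-1})=0$ gives $\xi=0$.
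\end{proof}

\subsection{Independence at marked points}

\begin{Proposition}\label{prop:mahler}
Let $\ba_1,\dots,\ba_g$ be independent marked maps over a variety $X$ defined over $\Qbar$. Let $U\subset X(\CC)$ be a nonempty open set on which all $G_i>0$. Then the entries of $\Omega_1\otimes\dots\otimes\Omega_g$, as functions on $U$, are linearly independent over $\Qbar(X)$.
\end{Proposition}

\begin{proof}
Suppose that $\langle\tau,\bigotimes\Omega_i\rangle=0$ on $U$, where $\tau\neq0$ has entries in $\cO(X)$. We work over a number field $k_0\ni\sqrt{-1}$ over which everything is defined, and put $K=k_0(X)$. Shrink $U$ to a relatively compact subset of $\{\text{all }G_i>0\}$.

\emph{Step 1: iterating the relation.} Let $R=K[u_1,w_1,\dots,u_g,w_g]\subset K(z)$. Let $\mathfrak m$ be its ideal at the origin and $\widehat R$ the completion. Put $\Theta(z)=\bigotimes\Omega(f_i,z_i)$, a vector over $\widehat R$. Let $z^{(l)}$ be as in Lemma~\ref{lem:dense}, and write $N=e^l$. By \eqref{fe}, there are nonzero vectors $\tau^{(l)}$ over $\cO(X)$ with
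\begin{equation}\label{rel}
 \langle\tau^{(l)},\Theta(z^{(l)})\rangle=0\quad\text{on }U.
\end{equation}
By \eqref{est}, every entry $a$ of $z^{(l)}$ or $\tau^{(l)}$ satisfies $\log|a|_v\le CN\lambda_v$ at all places. On $U$, for large $l$, the values of the $u_i,w_i$ at $z^{(l)}$ are at most $e^{-cN}$ in modulus, with $c>0$.

By Lemma~\ref{lem:dense}, some irreducible component $Z$ of the Zariski closure of $\{(z^{(l)},\tau^{(l)})\}$ over $K$ dominates $\Aff^{2g}$. We now write $\tau$ for the vector of coordinate functions on $Z$. It is nonzero.

\emph{Step 2: $\Lambda=\langle\tau,\Theta\rangle$ is not a zero divisor in $K(Z)\otimes_{K(z)}\operatorname{Frac}\widehat R$.} Let $L\subset\operatorname{Frac}\widehat R$ be generated over $K(z)$ by the entries of the $\Omega(f_i,z_i)$. In the coordinates $u_i,w_i$, the map $F$ is a germ fixing the origin whose Jacobian is not identically zero. So $F^*$ is injective on power series, and it preserves $L$ by \eqref{fe}. The algebraic closure of $K(z)$ in $L$ is finite over $K(z)$ and is preserved too. By Lemma~\ref{lem:inv}(2), applied over $\overline K$, it equals $K(z)$. Hence $K(Z)\otimes_{K(z)}L$ is a domain.

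The entries of $\Theta$ are products of series in separate variables, so they are linearly independent over $K(z)$ by Lemma~\ref{lem:func}. Thus $\Lambda$ is a nonzero element of this domain. Multiplication by $\Lambda$ remains injective after extending the field $L$.

\emph{Step 3: the auxiliary polynomial.} Let $\cM_j\subset K(Z)$ be the $R$-module generated by the monomials of degree $\le j$ in $\tau$. Let $r_j$ be its rank and $\widehat\cM_j=\cM_j\otimes\widehat R$. Fix a large integer $B$. Since $r_j$ grows at most polynomially, we can choose $j$ with $r_j>B^{2g}(r_j-r_{j-1})$.

By Step 2, $\widehat\cM_j/\Lambda\widehat\cM_{j-1}$ has rank $r_j-r_{j-1}$. So its quotient by $\mathfrak m^{BD}$ has $K$-dimension
\[
 (r_j-r_{j-1})(BD)^{2g}/(2g)!+O(D^{2g-1}).
\]
The elements of $\cM_j$ with coefficients of degree $\le D$ in the $u_i,w_i$ form a space of dimension at least $r_jD^{2g}/(2g)!$. So for some $D\geq j$ there is such an element $Q\ne0$ with
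\[
 Q\in\Lambda'\cM_{j-1}+\mathfrak m^{BD}\cM_j,
\]
where $\Lambda'$ is the truncation of $\Lambda$ at order $BD$. We clear denominators, so that all coefficients in this identity lie in $\cO(X)$.

Let $Q_l\in\cO(X)$ be the value of $Q\prod_iu_i^{-D}$ at $(z^{(l)},\tau^{(l)})$. For infinitely many $l$, this point lies in $Z$ and $Q_l\ne0$. For large such $l$, Step 1 and \eqref{rel} give
\begin{equation}\label{small}
 \log|Q_l|_v\le C'DN\lambda_v+\lambda'_v\ \text{ for all }v,\qquad
 \log|Q_l|\le(C'-cB)DN\ \text{ on }U.
\end{equation}
Here $C'$ is independent of $B,D,l$. The term $\lambda_v'$ accounts for the coefficients of $Q$ and is independent of $l$.

\emph{Step 4: the product formula.} Take a finite surjective morphism $\pi\colon X\to\Aff^e$. Choose $a\in\QQ(\sqrt{-1})^e$ and a rational $\varepsilon>0$ such that $a+\varepsilon\zeta\in\pi(U)$ for all tuples $\zeta$ of roots of unity. The preimage of the Galois orbit of $a+\varepsilon\zeta$ is a finite Galois-stable set. Its points have height bounded independently of $\zeta$, and a proportion at least $1/\deg\pi$ of them lie in $U$.

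Choose $\zeta$ so that $Q_l$ has no zero on this set, and average the product formula over the set. By \eqref{small},
$0\le(C''-c''B)DN+O(1)$ as $l\to\infty$,
with $C'',c''>0$ independent of $B$. This is false if $B>C''/c''$.
\end{proof}

\begin{Corollary}\label{cor:wedge}
In the same setting, let $X\to S$ be a smooth morphism over $\Qbar$ with irreducible fibers, where $S$ may be a point. Suppose that $\{\ba_i\}$ is admissible on the geometric generic fiber. Then the restriction of $\omega_1\wedge\dots\wedge\omega_g$ to the fibers does not vanish identically on $U$.
\end{Corollary}

\begin{proof}
Rado's theorem \cite{Ra} says that finitely many sets of vectors have a linearly independent system of representatives if any $s$ of the sets together span a space of dimension at least $s$. So there are coordinates $c_i$ of $\ba_i$ with $dc_1\wedge\dots\wedge dc_g\neq0$ as a relative form. Hence, in a rational basis of relative forms, some coefficient of $\bigwedge\omega_i$ is a nontrivial $\Qbar(X)$-linear combination of entries of $\bigotimes\Omega_i$.
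\end{proof}

\section{Non-degeneracy}\label{sec:nondeg}

In this section $X$ is a smooth affine complex variety of dimension $n$.

\subsection{Valuations and intersection numbers}
Choose a smooth projective compactification of $X$ whose boundary $E_1\cup\dots\cup E_s$ has simple normal crossings, with all intersections connected or empty. We may assume that the boundary is the support of an effective very ample divisor $A$.

Let $\cV$ be the set of real valuations of $\CC(X)$ trivial on $\CC$. Put $|a|_v=e^{-v(a)}$ and $\lambda(v)=v(A)$. The image of $\pi(v)=(v(E_1),\dots,v(E_s))$ is a union $\cC$ of coordinate cones of $\RR_{\geq0}^s$. We identify the points of $\cC$ with monomial valuations, and put $\cC_1=\cC\cap\{\lambda=1\}$.

For $a\in\cO(X)\setminus\{0\}$, the function $\log|a|$ is convex and piecewise linear on each cone, and $|a|_v\le|a|_{\pi(v)}$; see \cite{JM}. By \eqref{est}, the Green function $G$ of a marked map, viewed on $\cV$, is therefore continuous and convex on each cone, and
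\begin{equation}\label{retr}
 G\le G\circ\pi .
\end{equation}

We use the intersection theory of nef $b$-divisors, as in \cite{YZ}, in the following form. A \emph{model function} is $v\mapsto v(D)$, where $D$ is a $\QQ$-divisor on the boundary of some smooth compactification of $X$. Let $\cN$ be the closure of the set of model functions with $D$ nef, for the norm $\sup|\psi|/\lambda$, and put $\cD=\cN-\cN$. Intersection numbers extend continuously to $\cN$ and multilinearly to $\cD$. They satisfy $\psi_1\cdots\psi_n\geq0$ if $\psi_1\geq0$ and $\psi_2,\dots,\psi_n\in\cN$.

The cone $\cN$ is stable under maxima, since base point free boundary divisors give exactly the functions $\log\max|a_j|$ with the $a_j\in\cO(X)$ having no common zero. Consequently, if $\psi$ is sublinear on $\RR^s$, then $\psi\circ\pi+C\lambda\in\cN$, with $C$ depending only on the Lipschitz constant of $\psi$.

The function $\log^+|x_k|$ is the pullback of a point of $\mathbb P^1$. So \eqref{est} shows that $G\in\cN$, and that every product containing $G$ twice is zero.

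\begin{Lemma}\label{lem:int}
\begin{enumerate}
\item If $\psi_1,\dots,\psi_j\in\cD$ are nonnegative and $\min_i\psi_i=0$ on $\cV$, then every intersection number containing $\psi_1\cdots\psi_j$ is zero.
\item Let $S$ be a product of $n-2$ elements of $\cN$. Suppose that $G_1\cdot G_2\cdot S=0$, and that $G_i\cdot\lambda\cdot S>0$ for $i=1,2$. Then the linear forms $G_1\cdot S$ and $G_2\cdot S$ on $\cD$ are positively proportional.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) Write $\psi_i=a-b$ with $a,b\in\cN$, and take nef model functions $a',b'$ within $\varepsilon\lambda/2$ of $a,b$. The model function $\max\{a',b'+\varepsilon\lambda\}-(b'+\varepsilon\lambda)$ lies between $0$ and $\psi_i$. On a common compactification, the resulting $j$ effective divisors have no common point, so their product is zero. Let $\varepsilon\to0$.

(2) Since $G_1\le C\lambda$, we have $\lambda^2\cdot S>0$. By the Hodge index theorem, the form $(a,b)\mapsto a\cdot b\cdot S$ is negative semidefinite on $\lambda^\perp$. For some $\alpha>0$, the isotropic vector $G_1-\alpha G_2$ lies in $\lambda^\perp$. It therefore lies in the kernel of the form.
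\end{proof}

\subsection{Green functions at non-integral valuations}
We call $f$ \emph{integral} at $v$ if the $\delta_k$ and the coefficients of the $p_k$ all satisfy $|\cdot|_v\le1$.

\begin{Proposition}\label{prop:flat}
Let $v+\tau w$, $0\le\tau\le\tau_0$, be a segment in a cone of $\cC$. Suppose that $G(v)=0$ and $c:=\lim_{\tau\to0}G(v+\tau w)/\tau>0$. Then $f$ is integral at $v$.
\end{Proposition}

\begin{proof}
\emph{Step 1: Wronskians.} We use a derivation as in the proof of the Mason--Stothers theorem. Expand functions as Laurent series in local coordinates $z_j$ at a point of the stratum of the cone, and put $\theta=-\sum w_jz_j\,\partial/\partial z_j$. Along the segment, $|\theta a|\le|a|$ for every quotient $a$ of such series. If $a$ is a series and $\log|a|$ has derivative $\beta$ at $\tau$, then all dominant monomials have $\theta$-eigenvalue $\beta$, so $|\theta a/a-\beta|<1$ there.

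For $l>k$, put $W_{k,l}=x_l\,\theta x_k/D_k-x_k\,\theta x_l/D_l$. Then $\log|W_{k,l}|$ is convex in $\tau$, and
\begin{equation}\label{W1}
 |W_{k,l}|=|x_kx_l|\quad\text{where }\frac{\log|x_k|}{D_k}\text{ and }\frac{\log|x_l|}{D_l}\text{ have different derivatives.}
\end{equation}
Also $W_{k,l}/(x_kx_l)=-\sum_{j=k}^{l-1}D_{j+1}^{-1}\,\theta(a_j-1)/a_j$, where $a_j=x_{j+1}/x_j^{d_j}$. So \eqref{esc} gives
\begin{equation}\label{W2}
 |W_{k,l}|\le e^C|x_l|\,|x_k|^{-\kappa_k}\quad\text{where }D_kG>C .
\end{equation}

\emph{Step 2: rescaling.} By \eqref{est}, $\rho:=\limsup_k\log^+|x_k|_v$ is finite. After shifting the index $k$, which permutes the factors of $f$ cyclically, we have $\log^+|x_q|_v\to\rho$ along a sequence of multiples $q$ of $m$. Put $v_q(s)=v+sw/(cD_q)$. Then $D_{q+k}G(v_q(s))\to D_ks$ for $k\in\ZZ$ and $s\geq0$.

The convex functions $s\mapsto\log|x_{q+k}|_{v_q(s)}$ are locally bounded above, and they tend to $D_ks$ where $D_ks>C$. Along a subsequence they converge pointwise, for every $k\in\ZZ$, to convex functions $y_k$ on $[0,\infty)$. The function $y_k-D_ks$ is convex and eventually zero, hence nonnegative and non-increasing. Let $\sigma_k\le C/D_k$ be the infimum of its zero set. Note that $y_k(0)\le\rho=y_0(0)$.

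Suppose that $\sigma_k>0$, and take $l>k$ with $\sigma_l<\sigma_k$. The function
\[
 \limsup_q\log|W_{q+k,q+l}|_{v_q(s)}-D_ls+\kappa_kD_ks
\]
is convex, and bounded above for large $s$ by \eqref{W2}. So it is non-increasing. Almost everywhere on $(\sigma_l,\sigma_k)$ we have $y_k'<D_k$ and $y_l'=D_l$. Derivatives of convergent convex functions converge almost everywhere, so by \eqref{W1} the displayed function equals $y_k+\kappa_kD_ks$ almost everywhere on this interval. Letting $l\to\infty$, we see that $y_k+\kappa_kD_ks$ is non-increasing on $[0,\sigma_k]$. Therefore, for all $k$,
\begin{equation}\label{sig}
 (1+\kappa_k)D_k\sigma_k\le\rho,\qquad y_k'\in\{D_k\}\cup(-\infty,0)\ \text{ almost everywhere.}
\end{equation}

\emph{Step 3: the recurrence.} Write $p_k=x^{d_k}+\sum_ic_{k,i}x^i$ and $\Delta_k=\log|\delta_k|_v$. By \eqref{rec}, for each $s\geq0$ the maximum of the numbers
\begin{equation}\label{trop}
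 y_{k+1},\quad d_ky_k,\quad \log|c_{k,i}|_v+iy_k\ \ (i<d_k),\quad \Delta_k+y_{k-1}
\end{equation}
is attained twice. Put $s_k=\max\{\sigma_k,\sigma_{k+1}\}$. For $s>s_k$ the first two terms equal $D_{k+1}s$. By \eqref{sig}, the other finite terms have pairwise different derivatives almost everywhere there, so two of them agree only on a null set. It follows that
\begin{equation}\label{dom}
 \log|c_{k,i}|_v+iD_ks\le D_{k+1}s,\qquad \Delta_k+y_{k-1}(s)\le D_{k+1}s\qquad(s>s_k).
\end{equation}
If $\rho=0$, then all $s_k=0$, and letting $s\to0$ proves the proposition.

Suppose that $\rho>0$. By \eqref{sig}, $D_k\sigma_{k+1}\le\rho/3$, so $D_ks_k\le\rho/(1+\kappa_k)$. Let $k$ be an index with $y_k(0)=\rho$. At $s=0$, the term $d_k\rho$ of \eqref{trop} exceeds $y_{k+1}(0)$. By \eqref{dom}, it also exceeds each $\log|c_{k,i}|_v+i\rho$. So $d_k\rho\le\Delta_k+y_{k-1}(0)$, and
\begin{align*}
 (d_k-1)\rho&\le d_k\rho-y_{k-1}(0)\le\Delta_k\le D_{k+1}s_k-y_{k-1}(s_k+)\\
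 &\le\Bigl(d_k-\frac1{d_{k-1}}\Bigr)D_ks_k\le\frac{d_k-1/d_{k-1}}{1+\kappa_k}\,\rho\le(d_k-1)\rho .
\end{align*}
The last inequality is strict unless $d_k=2$. Equality holds throughout, so
\[
 d_k=2,\qquad y_{k-1}(0)=\rho,\qquad D_k\sigma_k=\rho/(1+\kappa_k),\qquad\sigma_{k-1}\le\sigma_k .
\]
This applies to $k=0$, and hence to $k=-1$. We obtain
\[
 \frac\rho2\le D_{-1}\sigma_{-1}\le D_{-1}\sigma_0=\frac\rho{2(1+\kappa_0)}<\frac\rho2,
\]
a contradiction.
\end{proof}

\subsection{Simultaneous escape}
The following lemma is a form of the geometric Northcott property of Gauthier--Vigny \cite{GV}.

\begin{Lemma}\label{lem:active}
If $\ba$ is not periodic and $\var(\ba)\geq1$, then $G$ is not identically zero on $\cV$.
\end{Lemma}

\begin{proof}
Otherwise, by \eqref{est}, all the $f^j(P)$, $j\geq0$, lie in a finite-dimensional subspace $V\subset\cO(X)^2$. Take $N>\dim V$, and take points $t_1,\dots,t_N\in X(\CC)$ that are generic and algebraically independent over a finitely generated field of definition. The forward orbit of $(P(t_i))_i$ under $\prod f_{t_i}$ lies in a proper linear subspace. Its Zariski closure has a periodic component containing a point of the orbit. By Lemma~\ref{lem:inv}(3), some $\ba(t_i)$ is periodic or two of them are related. In the first case $\ba$ is periodic. In the second, $\var(\ba)=0$ by Lemma~\ref{lem:sym}(1).
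\end{proof}

\begin{Proposition}\label{prop:escape}
Let $\ba_1,\dots,\ba_g$ be marked maps over $X$, with $g\geq2$ and $\var(\ba_1,\dots,\ba_g)\geq g$. Put $\gamma_i=\lambda^{n-g}\cdot\prod_{j\ne i}G_j$, and assume that $\gamma_i\cdot\lambda>0$ for every $i$. Then there is $v\in\cV$ with $G_i(v)>0$ for all $i$.
\end{Proposition}

\begin{proof}
Suppose that $\min_iG_i=0$ on $\cV$. By Lemma~\ref{lem:int}, $G_1\cdots G_g\cdot\lambda^{n-g}=0$, and the $\gamma_i$ are positive multiples of one linear form $\gamma$. Differences of sublinear functions are dense in the continuous functions on $\cC_1$. So there is a positive measure $\nu$ on $\cC_1$ with $\int\psi\,d\nu=\gamma\cdot(\psi\circ\pi)$ for all such differences $\psi$.

\emph{Step 1: every $G_i$ vanishes on $\operatorname{supp}\nu$.} Let $\psi\geq0$ be such a difference, vanishing on $\cC\cap\{G_i=0\}$. If $\psi(\pi(v))>0$, then $G_j(\pi(v))=0$ for some $j\neq i$, so $G_j(v)=0$ by \eqref{retr}. Lemma~\ref{lem:int}(1) gives $\gamma_i\cdot(\psi\circ\pi)=0$.

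\emph{Step 2: every $f_i$ is integral on $\operatorname{supp}\nu$.} Let $O\subset\cC_1$ be the open set where $f_i$ is not integral. The set $O\cap\{G_i=0\}$ is a countable union of compact convex sets $Y$, each in the relative interior of a face. By Step 1, it suffices to show that $\nu(Y)=0$.

By Proposition~\ref{prop:flat}, all directional derivatives of $G_i$ vanish at points of $Y$. The tangent cone of $\cC$ is the same at all these points, and the difference quotients are monotone by convexity. By Dini's theorem, they tend to zero uniformly. Let $\psi$ be the distance to the cone $\RR_{\geq0}Y$, which is sublinear. Then there is $\varepsilon=o(\eta)$, as $\eta\to0$, such that $G_i\le\varepsilon\lambda$ on $\cC\cap\{\psi\le\eta\lambda\}$.

Put $\beta=(\eta\lambda-\psi)^+\circ\pi$. By \eqref{retr}, $\min\{\beta,(G_i-\varepsilon\lambda)^+\}=0$ on $\cV$. Moreover $\beta=a-b$, where
\[
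 a=\max\{\eta\lambda,\psi\}\circ\pi+C\lambda,\qquad b=\psi\circ\pi+C\lambda
\]
lie in $\cN$, with $C$ independent of $\eta\le1$. Since $\gamma$ is proportional to $\gamma_j$ for $j\ne i$, we can write $\gamma=G_i\cdot S$ with $S$ a positive multiple of a product of elements of $\cN$. By Lemma~\ref{lem:int}(1),
\[
 \eta\,\nu(Y)\le\beta\cdot G_i\cdot S=\beta\cdot\min\{G_i,\varepsilon\lambda\}\cdot S
 \le\varepsilon\,a\cdot\lambda\cdot S=o(\eta).
\]
Hence $\nu(Y)=0$.

\emph{Step 3: all coordinates satisfy $|c|\le1$ on $\operatorname{supp}\nu$.} We omit the index $i$. As $\delta_k$ is a unit on $X$, the function $\log|\delta_k|$ is linear in $\pi$ and comes from a principal divisor. Its integral is therefore zero. So $|\delta_k|=1$ on $\operatorname{supp}\nu$ by Step 2.

At $v\in\operatorname{supp}\nu$, every $h_k^{\pm1}$ thus preserves the unit bidisc. Suppose that $P$ lies outside it. Then $\max\{|x_k|,|x_{k-1}|\}>1$ for all $k$. As $G(v)=0$, we must have $|x_k|<|x_{k-1}|$ for all $k\geq0$. Now \eqref{rec} forces $|x_{k-1}|=|x_k|^{d_k}>1$ for all $k\geq0$. This is impossible, because the value group of $v$ is finitely generated.

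\emph{Step 4.} Put $\Psi=\sum_c\log^+|c|$, summed over all coordinates of all the $\ba_i$. Since $0\le\Psi\le\Psi\circ\pi$, Step 3 gives $\gamma\cdot\Psi=0$. On the other hand, $\var\geq g$ implies that the coordinates define a generically finite map on a very general intersection of $n-g$ members of $|A|$. So $\Psi$ is big there, and $\gamma\cdot\Psi\geq\varepsilon'\gamma\cdot\lambda>0$ for some $\varepsilon'>0$. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{C}}\label{ss:C}

\begin{Theorem}\label{thm:nondeg}
If $\ba_1,\dots,\ba_g$ are independent and form an admissible set, then $G_1\cdots G_g\cdot\lambda^{n-g}>0$.
\end{Theorem}

\begin{proof}
We use induction on $g$. By Lemma~\ref{lem:active} for $g=1$, and by Proposition~\ref{prop:escape} for $g\ge2$, all the $G_i$ are positive at some $v\in\cV$. By \eqref{retr} and continuity, we may take $v$ to be a rational point of $\cC$, that is, a divisorial valuation. For large $k$, the number $\log|x_{i,k}|_v$ is then an arbitrarily large multiple of $\lambda(v)$. By \eqref{est}, all the complex Green functions $G_i$ are positive at the points of $X(\CC)$ close to a general point of this divisor.

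Write $X$ as the fiber, over a generic complex point, of a smooth family defined over $\Qbar$. By Corollary~\ref{cor:wedge}, the relative form $\bigwedge\omega_i$ is nonzero on a nonempty open subset of the total space. This subset meets the fiber over some generic complex point. That fiber is conjugate to $X$ under $\operatorname{Aut}(\CC)$, so it has the same intersection numbers. We may thus assume that $\bigwedge\omega_i\ne0$ at a point $t_0\in X(\CC)$.

Near $t_0$, suitable branches of $x_{i,k}^{1/D_{i,k}}$ converge uniformly to functions $\varphi_i$ with $d\log\varphi_i=\omega_i$. Complete the $\varphi_i$ to local coordinates by $\zeta_1,\dots,\zeta_{n-g}\in\cO(X)$. For large $k$, the image of $((x_{i,k}^{1/D_{i,k}})_i,\zeta)$ contains a fixed polydisc. Multiplying by roots of unity close to $1$, we see that $((x_{i,k})_i,\zeta)\colon X\to\Aff^n$ has degree at least $c\prod_iD_{i,k}$, with $c>0$ fixed. This degree is the intersection number of the $\log^+|x_{i,k}|$ and the $\log^+|\zeta_j|$. Let $k\to\infty$ and use $\log^+|\zeta_j|\le C\lambda$.
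\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
The mass of $T_1\wedge\dots\wedge T_g$ with respect to a Fubini--Study form of $A$ equals $G_1\cdots G_g\cdot\lambda^{n-g}$, by the integration formula for nef metrized line bundles \cite[\S5.4]{YZ}, \cite{Guo}. So Theorem~\ref{thm:nondeg} gives sufficiency.

Conversely, if $\ba_i$ is periodic, then $G_i=0$. If $\ba_i$ and $\ba_j$ are related, then $G_i\le CG_j$ on $\cV$, so any product with $G_i\cdot G_j$ and further factors in $\cN$ vanishes. If $\var(J)<\#J$, then $\bigwedge_{i\in J}T_i$ is generically pulled back from a variety of dimension less than $\#J$, so it vanishes.
\end{proof}

We record a consequence. Under the hypotheses of Theorem~\ref{thm:nondeg}, the positivity persists on a Zariski general intersection of $n-g$ members of $|A|$. Indeed, by \eqref{est} it can be tested on the $x_{i,k}$ for a single large $k$. So suppose that $n=g$. The nef model functions
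\[
 \Psi_k=\sum_iD_{i,k}^{-1}\log^+|x_{i,k}|
\]
tend to $\sum G_i$, and $(\sum G_i)^n>0$. Siu's inequality gives a rational $\varepsilon>0$, independent of $k$, such that $\Psi_k-\varepsilon\lambda$ is big for all large $k$. On a compactification to which the $x_{i,k}$ extend as maps to $\mathbb P^1$, we thus have
\begin{equation}\label{big}
 \sum_iD_{i,k}^{-1}\,x_{i,k}^*(\infty)-\varepsilon A\ \sim_\QQ\ B_k\geq0 .
\end{equation}

\section{Parameters of small height}\label{sec:small}

\subsection{Proof of (ii) $\Rightarrow$ (i) in Theorem~\ref{B}}
General complete intersections cover a dense subset of $X$, so we may assume that $\dim X=g$. By \eqref{hest}, and \eqref{big} for one large $k$, we have $h\le C(1+\sum\hhat_i)$ on a dense Zariski open set.

For every large $k$, the map $(x_{i,k})_i\colon X\to\Aff^g$ is dominant. So the points of this open set where all the $x_{i,k}$ are roots of unity are Zariski dense. At these points, \eqref{hest} gives $\sum\hhat_i\le C'2^{-k}(1+\sum\hhat_i)$. Hence $\sum\hhat_i=O(2^{-k})$. \qed

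\subsection{Three analytic lemmas}
Write $\langle Q\rangle_f=\int Q\,d\mu_f$ for a polynomial $Q$.

\begin{Lemma}\label{lem:cov}
Let $f$ be a complex map in normal form, and put $Q=x_0^{d_0-1}$ and $Q'=x_1^{d_1-1}$. Then
\[
 \langle QQ'\rangle_f-\langle Q\rangle_f\langle Q'\rangle_f=-\delta_1\Bigl(1-\frac1{d_0d_1}\Bigr)\neq0.
\]
\end{Lemma}

\begin{proof}
By (F3), it suffices to prove this for the average over the fixed points of $f^n$, with $N=nm\geq3$. These are the solutions of
\[
 p_k(x_k)=\alpha_kx_{k+1}+\beta_kx_{k-1}\qquad(k\in\ZZ/N),
\]
with $\alpha_k=1$ and $\beta_k=-\delta_k$. Regard all the $\alpha_k$, $\beta_k$ and lower coefficients of the $p_k$ as independent indeterminates. The quotient algebra is free on the monomials of degree $<d_k$ in each $x_k$. So the average of a monomial, being a normalized trace, is a polynomial in the indeterminates. It is homogeneous for the $\ZZ^N$-grading in which the $x_k$ have the standard basis vectors as degrees and the equations are homogeneous.

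Consider a term in the average of $QQ'$. Let $a_k$ be its total degree in $\alpha_k,\beta_k$, and $b_k$ its total degree in $\alpha_{k-1},\beta_{k+1}$. By homogeneity, $d_ka_k-b_k\le d_k-1$ for $k=0,1$, and $d_ka_k-b_k\le0$ otherwise. So $b_k\geq a_k$ for all $k$. When $a_k>0$, equality requires $k\in\{0,1\}$ and $a_k=1$. Since $\sum a_k=\sum b_k$, either the term involves no $\alpha$ or $\beta$, or it is a constant times $\alpha_0\beta_1$. In the same way, the averages of $Q$ and of $Q'$ involve no $\alpha$ or $\beta$.

When all $\alpha_k=\beta_k=0$, the equations decouple and the covariance is zero. So the covariance equals $c\,\alpha_0\beta_1$ for a constant $c$. Set $\alpha_0=\beta_1=1$ and all other indeterminates to zero. The system $x_0^{d_0}=x_1$, $x_1^{d_1}=x_0$ has $d_0d_1$ simple solutions. We have $QQ'=0$ at the origin and $QQ'=1$ at the others. Thus $c=1-1/(d_0d_1)$.
\end{proof}

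\begin{Lemma}\label{lem:mix}
Let $(f,P)$ be a marked map over $X$ with Green function $G$. Let $S$ be a positive closed current of bidimension $(1,1)$ on $X(\CC)$, and put $\mu=dd^cG\wedge S$. For $Q\in\cO(X)[x,y]$, put $Q_n(t)=Q(t,f_t^n(P(t)))$. Then for every continuous $\chi$ with compact support,
\[
 \int\chi\,Q_n\,d\mu\longrightarrow\int\chi(t)\,\langle Q(t,\cdot)\rangle_{f_t}\,d\mu(t).
\]
\end{Lemma}

\begin{proof}
Let $\Gamma_n(t)=(t,f_t^n(P(t)))$ and $S_n=d^{-n}(\Gamma_n)_*S$. By \eqref{est} and the Chern--Levine--Nirenberg inequality, the $S_n$ have bounded mass over compact subsets of $X$, where the fibers $\CC^2$ carry the Fubini--Study metric. Let $S_\infty$ be the limit of a subsequence.

The product of $S_\infty$ with a K\"ahler form of $X$ is zero. By positivity, $S_\infty$ is tangent to the fibers, and $\chi S_\infty$ is closed for every test function $\chi$ on $X$. So $S_\infty$ disintegrates into positive closed currents on the fibers. These are supported on $\{G^-=0\}$, since $G^-\circ\Gamma_n=d^{-n}G^-\circ\Gamma_0$. By (F2), they are multiples of $dd^cG^-_{f_t}$.

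As $G^+$ is continuous, $(\Gamma_n)_*\mu=dd^cG^+\wedge S_n$ tends to $dd^cG^+\wedge S_\infty$ along the subsequence. This limit has the form $\int\mu_{f_t}\,d\mu'(t)$. All these measures are supported on a fixed set that is proper over $X$, and they project to $\mu$. So $\mu'=\mu$, and the lemma follows.
\end{proof}

\begin{Lemma}\label{lem:hardy}
Let $\dim X=r$ and $U=\{G_1>0,\dots,G_r>0\}\subset X(\CC)$. Let $H_n$ be holomorphic functions on $X(\CC)$ that are locally uniformly bounded on $\overline U$ and tend to $0$ pointwise on $U$. Then $H_n\,T_1\wedge\dots\wedge T_r\to0$ weakly.
\end{Lemma}

\begin{proof}
On $U_j=\{G_1>0,\dots,G_j>0\}$, consider the measure
\[
 \nu_j=\bigwedge_{i\le j}(dG_i\wedge d^cG_i)\wedge\bigwedge_{i>j}T_i .
\]
We prove two assertions by descending induction on $j$: the measure $\nu_j$ is carried by $\overline U$, and $\int H_nh\,d\nu_j\to0$ for every $h\in L^1(\nu_j)$ vanishing outside a compact subset of $X$. For $j=r$ this is dominated convergence. The case $j=0$ gives the lemma.

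On $U_{j-1}$, write $\nu_{j-1}=dd^cG_j\wedge S$ with $S$ positive and closed, so that $\nu_j=dG_j\wedge d^cG_j\wedge S$ on $U_j$. Take smooth convex functions $\phi_\varepsilon$, zero on $(-\infty,\varepsilon]$, with $0\le\phi'_\varepsilon\le1$, converging uniformly to $\max\{\cdot,0\}$. Then
\[
 \phi_\varepsilon''(G_j)\,\nu_j=dd^c\phi_\varepsilon(G_j)\wedge S\longrightarrow\nu_{j-1},
\]
which proves the first assertion for $j-1$.

Let $\chi$ be a test function on $U_{j-1}$. The mass of $\nu_j$ on $\operatorname{supp}\chi$ is finite, being bounded by that of $dd^c(G_j^2)\wedge S$. By the Cauchy--Schwarz inequality, the measure $\bar\partial\chi\wedge\partial G_j\wedge S$ on $U_j$ equals $h\nu_j$ for some $h\in L^1(\nu_j)$. As $H_n$ is holomorphic, Stokes' formula gives, for a universal constant $c$,
\[
 \int\chi H_n\,d\nu_{j-1}=c\lim_{\varepsilon\to0}\int H_n\,\phi_\varepsilon'(G_j)\,\bar\partial\chi\wedge\partial G_j\wedge S
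 =c\int H_nh\,d\nu_j .
\]
This tends to zero with $n$. Test functions are dense in $L^1(\nu_{j-1})$ and the $H_n$ are locally uniformly bounded on $\overline U$, so the second assertion follows.
\end{proof}

\subsection{Proof of (i) $\Rightarrow$ (ii) in Theorem~\ref{B}}
Assume (i), and suppose that (ii) fails. Take a minimal subset $J=\{\ba_0,\dots,\ba_r\}$, after renumbering, with $\var(J)<\#J$. Then $\var(J)=r$, and all proper subsets are admissible. Replace $X$ by a smooth affine open subset of its image under the coordinates of $J$. Now $\dim X=r$, and there is a generic sequence $(t_j)$ with $\hhat_i(t_j)\to0$ for all $i$. If $r=0$, then $\ba_0$ is constant of height zero, hence periodic. So $r\geq1$.

Let $\phi(s_0,\dots,s_r)$ be $\sum a_is_i$ or $\max a_is_i$, with $a_i\in\QQ_{>0}$. For each $k$, the functions $\phi\bigl((D_{i,k}^{-1}\log^+|x_{i,k}|_v)_i\bigr)$ define a positive rational multiple of a pullback of $\cO(1)$ with its standard metrics. By \eqref{est}, these converge in the boundary topology of \cite{YZ} to a nef adelic $\QQ$-line bundle with Green functions $\phi(G_0,\dots,G_r)$. Its degree is positive by Theorem~\ref{thm:nondeg}, and its height tends to $0$ along $(t_j)$.

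By Theorem~\ref{thm:YZ}, the Galois orbits of the $t_j$ equidistribute to a probability measure $\mu$, and
\begin{equation}\label{MA}
 \bigl(dd^c\phi(G_0,\dots,G_r)\bigr)^r=\phi(G_0,\dots,G_r)^r\ \mu
\end{equation}
for every such $\phi$, where the factor on the right is an intersection number. The Galois averages of each $G_i\geq0$ tend to $0$, so all the $G_i$ vanish on $\operatorname{supp}\mu$. Comparing coefficients of the $a_i$ in \eqref{MA} for linear $\phi$, and using Theorem~\ref{thm:nondeg}, we get
\begin{equation}\label{prop}
 \bigwedge_{j\ne i}T_j=c_i\,\mu,\qquad c_i>0\qquad(0\le i\le r).
\end{equation}

\medskip\noindent
\textbf{Case 1.} \emph{All the $G_i$ are positive at some point of $X(\CC)$.}
By Corollary~\ref{cor:wedge}, there is a connected open set $U$ on which all $G_i>0$ and $\omega_1\wedge\dots\wedge\omega_r$ has no zero. Write $\omega_0=\sum_{j\geq1}b_j\omega_j$ with the $b_j$ holomorphic. We claim that $G_0=\sum b_jG_j$ on $U$.

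At a point where this fails, the $r$ forms $\omega_j/G_j-\omega_0/G_0$ are linearly independent over $\CC$. In particular, $(G_j/G_0)_j$ is a submersion there. Moving the point slightly, we may assume that $a_0G_0=\dots=a_rG_r$ at it, with $a_i\in\QQ_{>0}$. Then $a_jG_j-a_0G_0=\operatorname{Re}\zeta_j$ for local holomorphic coordinates $\zeta_j$. Hence
\[
 (dd^c\max a_iG_i)^r=(dd^c\max\{0,\operatorname{Re}\zeta_1,\dots,\operatorname{Re}\zeta_r\})^r,
\]
which is a positive multiple of Lebesgue measure on $\{\operatorname{Re}\zeta=0\}$. This contradicts \eqref{MA}, because $\mu(U)=0$. The claim follows.

Applying $\bar\partial$ to the claim gives $\bar\omega_0=\sum b_j\bar\omega_j$. So the $b_j$ are real, and hence constant. Choose a regular vector field $\xi$ over $\Qbar$ that, for each $i$, does not annihilate all the coordinates of $\ba_i$. The functions $\omega_i(\xi)$ are linearly dependent over $\CC$, so
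\[
 \det\bigl(\omega_i(\xi)(t_l)\bigr)_{0\le i,l\le r}=0\qquad\text{for all }(t_0,\dots,t_r)\in U^{r+1}.
\]
The $(r+1)^2$ marked maps $\ba_i(t_l)$ over $X^{r+1}$ are independent, by Lemma~\ref{lem:sym}(1). The determinant is a nontrivial linear combination of entries of $\bigotimes_{i,l}\Omega_i(t_l)$, since each $\Omega_i$ has an entry $1$ and different permutations use different entries. This contradicts Proposition~\ref{prop:mahler}.

\medskip\noindent
\textbf{Case 2.} \emph{$\min_iG_i=0$ on $X(\CC)$.}
Put $U=\{G_1>0,\dots,G_r>0\}$. Then $G_0=0$ on $\overline U$. Take $Q,Q'$ as in Lemma~\ref{lem:cov} for the family $f_0$. Define $Q_n,Q'_n$ as in Lemma~\ref{lem:mix} for $\ba_0$, and write $\langle Q\rangle$ for the function $t\mapsto\langle Q(t,\cdot)\rangle_{f_{0,t}}$. By \eqref{prop}, Lemma~\ref{lem:mix} with $S=T_2\wedge\dots\wedge T_r$ and Lemma~\ref{lem:hardy} both apply to $\mu$.

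By \eqref{est}, $Q_n$ and $Q_n'$ are locally uniformly bounded on $\overline U$. By Montel's theorem, we may restrict $n$ to a subsequence along which $Q_n$ converges on $U$. Fix a test function $\chi$. For each $n$, Lemma~\ref{lem:mix} provides $n'>n$ in the subsequence with
\[
 \Bigl|\int\chi\,(Q_{n'}-\langle Q\rangle)\,Q'_n\,d\mu\Bigr|<\frac1n .
\]
Lemma~\ref{lem:hardy} applies to $H_n=(Q_n-Q_{n'})Q_n'$. Hence, using Lemma~\ref{lem:mix} twice more,
\[
 \int\chi\langle QQ'\rangle\,d\mu=\lim\int\chi\,Q_nQ'_n\,d\mu
 =\lim\int\chi\langle Q\rangle Q_n'\,d\mu=\int\chi\langle Q\rangle\langle Q'\rangle\,d\mu .
\]
So $\langle QQ'\rangle=\langle Q\rangle\langle Q'\rangle$ holds $\mu$-almost everywhere, contrary to Lemma~\ref{lem:cov}. This completes the proof of Theorem~\ref{B}. \qed

\section{The set of periodic parameter values}\label{sec:per}

We prove Theorem~\ref{A}. The groups $E$ of the $f_i$ are finitely generated. So, after a base change as in \S\ref{ss:setting}, we may assume that they are defined over $\cO(X)$, together with any finite number of conjugacies and linearizations of involutions that we use.

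By Lemma~\ref{lem:sym}(3), the members of $\cA$ are non-periodic, so representatives of distinct classes are independent. Two sets $\cA_i$ that meet are equal. At any parameter, if one representative of a class in $\cA_i$ is periodic, then all the chosen representatives are. For centres this is the parity argument of Lemma~\ref{lem:sym}(3), which also works after reduction to any characteristic other than $2$.

\subsection{Result on non-density}
Suppose that $\Sigma$ is Zariski dense, and let $J\subset\cA$ be finite. Every member of $J$ is non-periodic but becomes periodic at some parameter, so it has $\var\geq1$. Let $Y\subset\Aff^M_\CC$ be the closure of the image of $X$ under the coordinates of $J$. Let $e$ be the transcendence degree over $\QQ$ of a finitely generated field of definition of $Y$.

We use the usual fibered power trick. Let $Y_N\subset\Aff^{MN}$ be the smallest subvariety defined over $\Qbar$ that contains $Y^N$. It is irreducible, of dimension at most $N\var(J)+e$, and it carries $N\cdot\#J$ marked maps. These are independent, because those on different factors of $Y^N$ are unrelated by Lemma~\ref{lem:sym}(1).

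The locus where they are all periodic is dense in $Y^N$. It is a countable union of subvarieties defined over $\Qbar$, so its algebraic points are dense in $Y_N$. Theorem~\ref{B} gives $N\cdot\#J\le N\var(J)+e$. Taking $N>e$, we obtain $\#J\le\var(J)$. Thus $\cA$ is admissible.

\subsection{Result on density}
Suppose that $\cA$ is admissible, and put $n=\#\cA$. We may assume that $n\geq1$. Since $X$ can be replaced by any dense open subset, it suffices to show that $\Sigma\ne\emptyset$. We lift points from a finite field, an idea taken from Fakhruddin \cite{Fa}.

Restrict the families and their symmetries to a general complete intersection of dimension $n$, again called $X$. Then \eqref{big} holds for representatives of $\cA$. Fix a large $k$. Spread out all the data, including \eqref{big}, over a finitely generated ring $\Lambda\subset\CC$ containing $1/2$. We obtain a smooth $\Lambda$-scheme $\mathcal X$ whose complex fiber is $X\setminus B_k$.

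\emph{No curve in a closed fiber of $\mathcal X$ has all the $P_i$ periodic at its generic point.} Indeed, on the smooth completion of such a curve, \eqref{est} with $G=0$ gives $\deg x_{i,k}\le C\deg A$ for each member of $\cA$. Here $C$ is independent of $k$ and of the characteristic. By \eqref{big}, $\varepsilon\deg A\le Cn2^{-k}\deg A$, which is false for large $k$.

Let $\bar t$ be a closed point of $\mathcal X$. Its residue field is finite, so every $P_i(\bar t)$ is periodic. For each of the distinct sets $\cA_i$, we give at most $\#\cA_i$ equations on $\mathcal X$ that hold at $\bar t$ and force $P_i$ to be periodic.

If $\#\cA_i\geq2$, take the two equations $f_i^N(P_i)=P_i$, where $N$ is the period at $\bar t$.

If $\#\cA_i=1$, then by Lemma~\ref{lem:sym}(2) a reversing involution $\sigma$ fixes $P_i$. We claim that some reversing involution $\sigma'$ with a mirror fixes $P_i(\bar t)$. If $\sigma$ has a mirror, take $\sigma'=\sigma$. Otherwise $P_i$ is a centre, and $f_i$ has a mirror by Lemma~\ref{lem:sym}(4). By parity, this mirror meets the $E$-orbit of $P_i(\bar t)$, so a conjugate of its involution will do.

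Conjugating $\sigma'$ by $f_i^N$, for a suitable multiple $N$ of the period at $\bar t$, we may also assume that $\ell(\sigma\sigma')\ne0$. Then a power of $\sigma\sigma'$ is a nontrivial power of $f_i$. So the single equation stating that $P_i$ lies on the mirror of $\sigma'$ forces $P_i$ to be periodic.

We now have at most $n$ equations. An irreducible component of their zero locus through $\bar t$ has dimension at least $\dim\mathcal X-n=\dim\Lambda$. Its fiber through $\bar t$ contains no curve, as shown above. So this component dominates $\operatorname{Spec}\Lambda$, and it has a point in the complex fiber. This point lies in $\Sigma$. The proof of Theorem~\ref{A} is complete. \qed

\end{document}
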